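\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ii}{\textup i}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Emptiness formation in the XXZ chain]
{Emptiness formation in the critical XXZ chain\\ for both signs of the anisotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the asymptotic formula conjectured by Korepin, Lukyanov, Nishiyama and Shiroishi for the emptiness formation probability of the XXZ chain, for every anisotropy $-1<\Delta<1$. To reach negative $\Delta$, we use complex interpolation and a new integral formula with positive integrand.
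\end{abstract}

\maketitle

\section{Introduction}

In 2002, Korepin, Lukyanov, Nishiyama and Shiroishi \cite{klns} made a precise conjecture about the ground state of the infinite spin chain with Hamiltonian
$$\sum_j\left(\sigma_j^x\sigma_{j+1}^x+\sigma_j^y\sigma_{j+1}^y+\Delta\sigma_j^z\sigma_{j+1}^z\right),\qquad \Delta=\cos\zeta,\quad \zeta=\pi\nu,\quad 0\leq\nu<1.$$
It states that the probability $P_n$ of finding $n$ consecutive spins up, known as the emptiness formation probability, satisfies
\begin{equation}\label{con}P_n\sim A\,n^{-\gamma}C^{-n^2},\qquad n\to\infty,\end{equation}
where $A>0$ is unspecified and
\begin{equation}\label{cg}
C=\frac{\Gamma(1/4)^2}{\pi\sqrt{2\pi}}\exp\left(-\int_0^\infty\frac{e^{-t}\sinh^2(\nu t)}{\cosh(2\nu t)\sinh t}\frac{dt}t\right),\qquad
\gamma=\frac1{12}+\frac{\nu^2}{3(1-\nu)}.
\end{equation}
This is known for $\Delta=0$, where $P_n$ is a Toeplitz determinant \cite{stn}, and for $\Delta=1/2$, where $2^{n^2}P_n$ counts alternating sign matrices \cite{k2,rs}. For general $\Delta$, Kitanine, Maillet, Slavnov and Terras \cite{k3} obtained the rate $C$ from a heuristic saddle point analysis. Crawford, Ng and Starr \cite{cns} proved upper and lower bounds of Gaussian type, without identifying the rate.

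We will prove \eqref{con} for all $-1<\Delta<1$, see Theorem \ref{mt}. We do not treat the endpoint $\Delta=1$, and we do not evaluate $A$. Our starting point is the multiple integral for $P_n$ from \cite{jm,kmt}, in the symmetric form \eqref{pi} found in \cite{k1}. All our results are statements about that integral.

The integrand contains an Izergin--Korepin determinant, and in general it changes sign. In \S\ref{ss} we split each matrix element into two Cauchy kernels, which leads to a Coulomb gas with particles of two colours. When $\Delta\leq0$, the resulting integrals diverge. We therefore study a deformation $P_n(\alpha)$ of $P_n=P_n(0)$, which is given by a convergent gas on the two lines $\re\alpha=\pm\zeta$. We find the asymptotics on these lines in \S\ref{scs}--\ref{as}, and interpolate between them in \S\ref{ps}.

Interpolation does not exclude that $A=0$. To do so, we derive in \S\ref{ds} a second formula for $P_n(\alpha)$, which may be of independent interest. It shows, for instance, that $P_{2m}$ is the mean value of $\prod_{j=1}^m(2+2\cosh t_j)^{-1}$ for an explicit probability measure.

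The idea of splitting the determinant is not ours. Colomo and Pronko \cite{cp} observed that the weight behind the homogeneous Izergin--Korepin determinant is a difference of two Meixner--Pollaczek weights, and Rosengren \cite{r} developed such decompositions into a method for evaluating determinants related to plane partitions. Our identity \eqref{sp} is the Fourier transform of this splitting. We also use two familiar devices from random matrix theory, namely, infinitesimal changes of variables \cite{j} and Gaussian linearization of a pair interaction (as in \cite{s}). Lemma \ref{ll} is in the spirit of the vanishing integrals of Rains and Vazirani \cite{rv}.

\section{Preliminaries on determinants and Ruijsenaars functions}

We fix $0<\zeta<\pi$ and write $p=\pi/\zeta$, $\sh y=\sinh(\zeta y)$ and
$$W(y)=\frac{\zeta\sinh(\pi y)}{\pi\sh y},\qquad g(y)=\log\left|\frac{\sh y}{\sh(y+\ii)}\right|,\qquad c_0=\frac{\zeta}{2\pi\sin\zeta}.$$
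The letters $c$ and $K$ denote small and large positive constants, which may change from line to line. The sum of the coordinates of a vector $y$ is denoted $\Sigma y$.

We will often use the \emph{two constants theorem}. If $F$ is analytic with $|F|\leq b$ in a plane domain, and $|F|\leq a\leq b$ on a segment in the domain, then $|F|\leq a^cb^{1-c}$ on any given compact subset, with $c>0$ depending only on the geometry.

Let $\rho$ be a smooth real $M$-periodic function whose integral over a period is an integer $k\geq0$, and let $r_j=\int_0^M\rho(y)e^{-2\pi\ii jy/M}dy$. The \emph{Borodin--Okounkov identity} \cite{bo,gc} states that the $k\times k$ Toeplitz determinant with symbol $\exp\sum_{j\neq0}r_jz^j/|j|$ equals
\begin{equation}\label{bo}\exp\Big(\sum_{j\geq1}|r_j|^2/j\Big)\det(1-\mathcal H_\rho^\ast\mathcal H_\rho),\qquad \mathcal H_\rho=(u_{-j-l-1})_{j,l\geq0},\end{equation}
where $u_j$ are the Fourier coefficients of $u(y)=\exp(2\pi\ii\int_{-M/2}^y\rho)$. Since $|u|=1$, the operator $\mathcal H_\rho$ is a contraction.

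We also need a theorem of Borcea and Br\"and\'en on \emph{mixed determinants} \cite{bb}. If $\mathcal A$ is a positive definite matrix with principal submatrices $\mathcal A_S$, then $\sum_Sz^{|S|}\det\mathcal A_S\det\mathcal A_{S^c}$ has only real zeros.

To introduce the \emph{Ruijsenaars functions}, let
\begin{gather*}
\kappa(t)=\frac1{\cosh t+\cos\zeta},\qquad v(t)=(\cosh t-1)(\cosh t-\cos2\zeta),\\
U(y)=\prod_{j<k}W(y_j-y_k)^2e^{2g(y_j-y_k)},\qquad V(\la)=\prod_{j<k}v(\la_j-\la_k)
\end{gather*}
and $\kappa(\la,\la')=\prod_{j,k}\kappa(\la_j-\la_k')$. Put $\Psi_1(y;\la)=e^{\ii y\la}$ and
\begin{equation}\label{rec}
\Psi_{n+1}(y,t;\la)=\int_{\R^n}e^{\ii t(\Sigma\la-\Sigma\la')}\kappa(\la,\la')\Psi_n(y;\la')V(\la')\,d\la'.
\end{equation}
For real arguments, $\Psi_n(0;\la)>0$ and $|\Psi_n(y;\la)|\leq\Psi_n(0;\la)$. These are the wave functions of Halln\"as and Ruijsenaars \cite{hr}, with periods $1$, $p$ and coupling $p-1$ in the variables $y$. For these parameters the double sine functions become elementary, and the results of \cite{b2,b3,hr} take the following form. We write $\propto$ for equality up to a non-zero factor depending only on $n$ and $\zeta$.

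Up to such a factor, $\Psi_n$ is also given by \eqref{rec} with $y$ and $\la$ interchanged and $(\kappa,V)$ replaced by $(1/W,U)$. It is symmetric in each set of variables. The second recursion shows that, for real $\la$, $\Psi_n$ is analytic for $|\im y_j|<1$ and that
\begin{equation}\label{gr}\Psi_n(y;\la)\prod_{j<k}W(y_j-y_k)=O\big(e^{\ve\sum_j|y_j|}\big),\qquad |\im y_j|\leq\tfrac12,\end{equation}
for each $\ve>0$. The difference equations for $\Psi_n$ are
\begin{multline}\label{mac}
\sum_{\epsilon\in\{\pm1\}^n}e^{s\Sigma\epsilon}\prod_{\epsilon_j=1,\,\epsilon_k=-1}\frac{\sh(\ii-y_j+y_k)}{\sh(y_j-y_k)}\,\Psi_n(y+\ii\epsilon/2;\la)\\
=\Psi_n(y;\la)\prod_j2\cosh(s-\la_j/2).
\end{multline}
For real arguments, it satisfies the Baxter integral equations
\begin{align}
\label{ba}\frac{c_0^n}{n!}\int_{\R^n}\frac{e^{\ii t\Sigma y}\,\Psi_n(y;\la)}{\prod_jW(y_j)^n}\,U(y)\,dy&=\Psi_n(0;\la)\prod_j\frac{\kappa(\la_j+t)}2,\\
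\label{bb}\int_{\R^n}e^{\ii t(\Sigma\la-\Sigma\la')}\kappa(\la,\la')\Psi_n(y;\la')V(\la')\,d\la'&\propto\frac{\Psi_n(y;\la)}{\prod_jW(y_j-t)}.
\end{align}
Finally, $f\mapsto\int f(\la)\Psi_n(\cdot\,;\la)V(\la)\,d\la$ is a constant multiple of a unitary map from the symmetric functions in $L^2(V)$ to those in $L^2(U)$.

\section{Splitting the determinant}\label{ss}

Consider the Izergin--Korepin determinant
$$R(x)=\lim_{\xi\to0}\frac{\prod_{j,k}\phi(x_j-\xi_k)}{\prod_{j<k}\sh(x_j-x_k)\sh(\xi_j-\xi_k)}\det_{1\leq j,k\leq n}\left(\frac1{\phi(x_j-\xi_k)}\right),$$
where $\phi(x)=\sh(x+\ii/2)\sh(x-\ii/2)$. We define $P_n(\alpha)=\int_{\R^n}\mathcal I_\alpha(x)\,dx$, with
\begin{equation}\label{pi}
\mathcal I_\alpha(x)=\frac{p^{\binom n2}R(x)}{2^nn!}\prod_{j<k}\frac{\sh(x_j-x_k)\sinh\pi(x_j-x_k)}{\sh(x_j-x_k+\ii)\sh(x_j-x_k-\ii)}\prod_j\frac{e^{\alpha x_j}}{\cosh^n(\pi x_j)}.
\end{equation}
After rescaling by $\zeta$, the formula of \cite{k1}, as given in \cite[Eq.\ (2.1)]{k3}, reads $P_n=P_n(0)$. Since $R$ is a Laurent polynomial of degree at most $n-1$ in each $e^{\pm\zeta x_j}$, we have $\mathcal I_0=O(e^{-\pi\sum|x_j|})$. Thus, $P_n(\alpha)$ is analytic for $|\re\alpha|<\pi$ and bounded on closed substrips. It is even, since $R(-x)=R(x)$.

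For $s=(s_1,s_2)$ with $|\re s_1|<\pi-\zeta$, let
$$G_n(s;\Phi)=\frac{c_0^n}{n!}\sum_{\epsilon\in\{\pm1\}^n}\int_{\R^n}e^{s_1\Sigma y+s_2\Sigma\epsilon}\,\frac{\prod_{j<k}W(y_j-y_k)}{\prod_jW(y_j)^n}\prod_{\substack{j<k\\\epsilon_j=\epsilon_k}}e^{2g(y_j-y_k)}\,\Phi\Big(y+\frac{\ii\epsilon}2\Big)dy$$
and $G_n(s)=G_n(s;1)$.

\begin{lemma}\label{sl}
Let $\Phi$ be analytic and of subexponential growth for $|\im x_j|\leq1/2$. If $|\re\alpha+\zeta|<\pi-\zeta$, then
$$\int_{\R^n}\mathcal I_\alpha(x)\Phi(x)\,dx=G_n\big((\zeta+\alpha,\ii\zeta+\ii\alpha/2);\Phi\big).$$
\end{lemma}

\begin{proof}
In the $j$th row of the determinant, insert
\begin{equation}\label{sp}
\frac1{\phi(x)}=\frac{\ii}{\sin\zeta}\sum_{\epsilon_j=\pm1}\frac{\epsilon_j\,e^{\zeta(x+\ii\epsilon_j/2)}}{\sh(x+\ii\epsilon_j/2)}.
\end{equation}
By linearity, we get $2^n$ Cauchy determinants. We evaluate them and substitute $x=y+\ii\epsilon/2$. Apart from $p^{\binom n2}/2^nn!$, the term of $\mathcal I_\alpha$ labelled by $\epsilon$ then has a factor
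$$\frac{\ii\epsilon_j}{\sin\zeta}\,\frac{e^{(\zeta+\alpha)y_j+\ii\epsilon_j(\zeta+\alpha/2)}}{(\ii\epsilon_jpW(y_j))^n}$$
for each $j$. For each $j<k$, it has a factor $-\epsilon_j\epsilon_kpW(y_j-y_k)$, multiplied by $e^{2g(y_j-y_k)}$ if $\epsilon_j=\epsilon_k$. The signs and powers of $\ii$ cancel, and the remaining constants combine to $c_0^n/n!$. Since $p>1$, this term is analytic on the contours $y\in\R^n-\ii t\epsilon$, $0\leq t\leq1/2$. It is $O(\exp((|\re\alpha+\zeta|-\pi+\zeta)\sum|y_j|))$ there, so we may move from $t=1/2$ to $t=0$.
\end{proof}

The line $\re\alpha=-\zeta$ is always allowed in Lemma \ref{sl}, whereas $\alpha=0$ is allowed only if $\Delta>0$.

\section{A dual integral}\label{ds}

Write $n=2m+r$ with $r\in\{0,1\}$. Consider the points $\la=(t_1,-t_1,\dots,t_m,-t_m)$, $t_j>0$, with a zero appended if $r=1$. On these we put the measure
$$d\mathfrak m_n(\la)=\prod_{j<k}v(t_j-t_k)v(t_j+t_k)\prod_{j=1}^mv(t_j)^r\sinh(t_j)\coth\Big(\frac{pt_j}2\Big)dt_j.$$

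\begin{lemma}\label{ll}
For real $y$, we have the absolutely convergent integral
$$\int\Psi_n(y;\la)\,d\mathfrak m_n(\la)\propto\prod_{j<k}W(y_j-y_k)^{-1}.$$
\end{lemma}

\begin{proof}
We first show that, for $\la'\in\R^n$,
\begin{equation}\label{in}\int\kappa(\la,\la')\,d\mathfrak m_{n+1}(\la)\propto\int\kappa(\la,\la')\,d\mathfrak m_n(\la).\end{equation}
Let $u_j=\cosh(\la_j+\ii\zeta)$ and $f_k(u)=1/(u+\cosh\la_k')$. On the support of either measure, $\kappa(\la,\la')=\prod_{j,k}f_k(u_j)$, and the density is proportional to $\prod_{j<k}(u_j-u_k)\prod_j\coth(pt_j/2)$. Multiply \eqref{in} by the Vandermonde product of the numbers $\cosh\la_k'$. By Cauchy's formula, each integrand becomes a multiple of $\det(f_k(u_j))\prod_j\coth(pt_j/2)$, with an additional function $f_0=1$ on the left. By de Bruijn's formula, each side is then proportional to the Pfaffian of the matrix
$$\langle f_k,f_l\rangle=\operatorname{PV}\int_{-\infty}^\infty f_k(\cosh(t+\ii\zeta))\,f_l(\cosh(t-\ii\zeta))\coth\Big(\frac{pt}2\Big)dt,$$
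bordered by the values $f_k(\cos\zeta)$ when its size is odd.

In $\langle f_k,f_0\rangle$, $k\geq1$, we move the contour to $\im t=-\zeta$, where the integrand is an odd function of $\re t$. Only half the residue at $0$ remains, so $\langle f_k,f_0\rangle=-2\ii\zeta f_k(\cos\zeta)$. For odd $n$, the two Pfaffians are therefore proportional. For even $n$, we subtract a multiple of the border from the row and column of $f_0$. This leaves a single non-zero entry in that row, and expansion along it gives \eqref{in}.

Now integrate \eqref{rec} against $\mathfrak m_{n+1}$ and recall that $\Sigma\la=0$. By \eqref{in} and \eqref{bb},
$$\int\Psi_{n+1}(y,t;\la)\,d\mathfrak m_{n+1}(\la)\propto\prod_jW(y_j-t)^{-1}\int\Psi_n(y;\la)\,d\mathfrak m_n(\la).$$
For $y=0$, $t=0$ all integrands are positive, and they dominate those of the general case. The lemma follows by induction.
\end{proof}

We apply Lemma \ref{sl} with $\re\alpha=-\zeta$ and $\Phi=\Phi_\la$ the function in \eqref{gr}. Since
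$$\frac{W(y+\ii)}{W(y)}\,e^{-2g(y)}=\frac{\sh(\ii-y)}{\sh y},$$
the sum over $\epsilon$ is computed by \eqref{mac} and then the integral by \eqref{ba}. Using
$$\cosh\Big(\frac{\la-\ii\alpha}2-\ii\zeta\Big)\kappa(\la-\ii\alpha-\ii\zeta)=\frac1{2\cosh((\la-\ii\alpha)/2)},$$
we find that
\begin{equation}\label{ev}\int_{\R^n}\mathcal I_\alpha(x)\Phi_\la(x)\,dx=\frac{\Psi_n(0;\la)}{\prod_j2\cosh((\la_j-\ii\alpha)/2)}.\end{equation}
By analytic continuation, this holds for $|\re\alpha|<\pi$.

By Lemma \ref{ll}, $\int\Phi_\la(x)\,d\mathfrak m_n(\la)$ is independent of $x$, so we want to integrate \eqref{ev} against $\mathfrak m_n$. We justify the interchange of integrals for imaginary $\alpha$, with constants depending on $n$. Let $S(\la)=\sum_{j<k}|\la_j-\la_k|$. For increasingly ordered vectors, the triangle inequality gives
$$\sum_{j,k}|\la_j-\la_k'|\geq S(\la)+S(\la')+\sum_j|\la_j-\la_j'|.$$
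Since $V(\la')\leq Ke^{2S(\la')}$, the norm of $\kappa(\la,\cdot)$ in $L^2(V)$ is $O(e^{-S(\la)})$. By \eqref{bb} and unitarity, so is the norm of $\Psi_n(x;\la)/\prod_jW(x_j)$ in $L^2(U)$. The left-hand side of \eqref{ev} is a multiple of the pairing of this function with $R(x)\prod_jW(x_j)e^{\alpha x_j}\cosh^{-n}(\pi x_j)$. The latter belongs to $L^2(U)$, since its product with $U^{1/2}$ is $O(e^{-\zeta\sum|x_j|})$. Finally, $e^{-S(\la)}d\mathfrak m_n\leq K\prod_je^{-t_j}dt_j$. Thus, Fubini's theorem applies. Continuing analytically in $\alpha$, we obtain our second formula for $P_n(\alpha)$.

\begin{theorem}\label{dt}
Let $n=2m+r$ and $|\re\alpha|<\pi$. Then, $P_n(\alpha)$ is the mean value of
$$\frac1{(2\cos(\alpha/2))^r}\prod_{j=1}^m\frac1{2(\cosh t_j+\cos\alpha)}$$
with respect to the probability measure proportional to $\Psi_n(0;\la)\,d\mathfrak m_n(\la)$. In particular, $0<P_n(\ii\tau)\leq P_n$ for real $\tau$.
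\end{theorem}

As an example, when $n=2$ and $\Delta=0$ the measure is proportional to $t\,dt/\sinh t$, and we recover the known value $P_2=1/4-1/\pi^2$.

\section{Screening}\label{scs}

Our analysis of $G_n$ rests on one principle. We view $G_n$ as the partition function of particles in a smooth background charge. Where the background is dense, it can be modified, and particles can be added with it, at a negligible cost.

For an even kernel $h$ and a signed measure $q$, let $h[q]=\iint h(y-y')\,dq(y)\,dq(y')$. If $h(y)-\log|y|$ is smooth at $0$, we use the convention
$$h(0)=\lim_{y\to0}\big(h(y)-\log(2\pi|y|)\big).$$
For instance, $e^{g(0)}=c_0$. Let $w=\log W$. Computing Fourier transforms by residues gives
\begin{align*}
a_1(\omega)&:=\widehat{(w+g)''}(\omega)=\cosh(\omega)\,\widehat{w''}(\omega)=\frac{\pi\omega\sinh((p-1)\omega/2)\cosh\omega}{\sinh(\omega/2)\sinh(p\omega/2)},\\
a_2(\omega)&:=-\hat g(\omega)=\frac{2\pi\sinh((p-1)\omega/2)\sinh(\omega/2)}{\omega\sinh(p\omega/2)}.
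\end{align*}
Note that $a_1(0)=2a_2(0)=2(\pi-\zeta)$. The probability density $\mu(y)=1/(2\cosh(\pi y/2))$ has Fourier transform $1/\cosh\omega$. Hence $(w+g)\ast\mu-w$ is linear, and since it vanishes at infinity,
\begin{equation}\label{eq}(w+g)\ast\mu=w.\end{equation}
Moreover,
\begin{equation}\label{lc}-\frac12\int g\mu=\int_0^\infty\frac{\sinh((1-\nu)t)\sinh(\nu t)}{\sinh(t)\cosh(2\nu t)}\frac{dt}t=\log C.\end{equation}
To see that this agrees with \eqref{cg}, write $\sinh((1-\nu)t)=e^{-\nu t}\sinh t-e^{-t}\sinh(\nu t)$. The first term contributes $\sum_{k\geq0}(-1)^k\log\frac{2k+2}{2k+1}=\log(\Gamma(1/4)^2/\pi\sqrt{2\pi})$.

From now on, $n$ may be any large real number. We put $L=\log n$ and $J_\ve=\{y:|y|\leq2(1-\ve)L/\pi\}$, so that $n\mu\geq cn^\ve$ on $J_\ve$. A \emph{system} consists of particle numbers $k_\pm\geq0$ and backgrounds $\rho_\pm=n\mu/2+\sigma_\pm$, where $\sigma_\pm$ are smooth, real and supported in $J_0$, and $\int(\rho_++\rho_-)=k_++k_-$. If $\eta_\pm$ is the sum of unit masses at the particles of colour $\pm$, we write
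\begin{gather*}q_\pm=\eta_\pm-\rho_\pm,\qquad q=q_++q_-,\qquad d=q_+-q_-,\\
-H=\tfrac12w[q]+g[q_+]+g[q_-]=\tfrac12(w+g)[q]+\tfrac12g[d].\end{gather*}
The total mass $Q$ of $d$ is called the \emph{charge} of the system. Its partition function is
$$Z=\int^\ast e^{-H+s_1\langle y,q\rangle},$$
where $\int^\ast$ denotes integration over all particles, divided by $k_+!\,k_-!$. We always assume that $s_1$ is bounded and $|\re s_1|\leq(\pi-\zeta)/2$. For integer $n$, completing the square by \eqref{eq} and \eqref{lc} gives
\begin{equation}\label{sq}C^{n^2}G_n(s)=\sum_{k_++k_-=n}e^{s_2Q}Z,\qquad \sigma_\pm=0.\end{equation}

A function $f$, depending on $n$, is called \emph{tame} if $|f^{(j)}|\leq L^{K(j+1)}j!^2$ for all $j\geq0$. All cutoff and bump functions below are taken from the Gevrey class $|f^{(j)}|\leq K^{j+1}j!^2$, and are thus tame. A quantity is \emph{negligible} if it is $O(\exp(-L^r))$ for every $r$. Our estimates are uniform once the constants in the hypotheses are fixed.

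We first consider one colour on the circle $\R/M\mathbb Z$. Let $g_0(y)=\log|2\sin(\pi y/M)|$. For $\rho$ and $k$ as in \eqref{bo} and $f$ smooth and complex, let
$$I(\rho,f)=\frac1{k!}\int_{[0,M]^k}\exp\big(g_0[\eta-\rho]+\langle f,\eta-\rho\rangle\big).$$

\begin{lemma}\label{cl}
We have $|I(\rho,f)|\leq\exp\sum_{j\geq1}j|f_j|^2$, where $f_j$ are the Fourier coefficients of $\re f$. Suppose also that $L^2\leq M\leq L^K$, that $f$ is tame, that $\rho$ and $\tilde\rho$ differ from the periodization of $n\mu/2$ by tame functions, and that $\rho=\tilde\rho$ outside $J_\ve$, where $\ve>0$. Then, $I(\rho,f)-I(\tilde\rho,f)$ is negligible, even if the masses of $\rho$ and $\tilde\rho$ differ.
\end{lemma}

\begin{proof}
By Heine's formula and \eqref{bo}, $I(\rho,0)=\det(1-\mathcal H_\rho^\ast\mathcal H_\rho)\leq1$. For real $f$, completing the square gives
$$I(\rho,f)=e^{\sum_{j\geq1}j|f_j|^2}I(\rho+f^\sharp,0),\qquad f^\sharp(y)=\frac1M\sum_j|j|f_je^{2\pi\ii jy/M}.$$
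Since $|I(\rho,f)|\leq I(\rho,\re f)$, the first statement follows. For the second, the two constants theorem applied to $t\mapsto\re f+t\im f$ reduces us to real $f$. As $f^\sharp$ is tame, we may then take $f=0$.

The masses differ by an integer, so the functions $u$ and $\tilde u$ from \eqref{bo} agree outside $J_\ve$. Thus, $u-\tilde u=\varphi u-\varphi\tilde u$, with $\varphi$ a cutoff supported within distance $1$ of $J_\ve$. The $(-j)$th Fourier coefficient of $\varphi u$ is $M^{-1}\int\varphi e^{\ii\Theta}$, where $\Theta'=2\pi(\rho+j/M)$. For $j\geq1$, we have $\Theta'\geq b_j:=cn^\ve+j/M$ and $|\Theta^{(l+1)}|\leq L^{Kl}l!^2\,\Theta'$ on the support of $\varphi$. By Fa\`a di Bruno's formula, $|(1/\Theta')^{(l)}|\leq L^{Kl}l!^2/b_j$. Integrating by parts $l$ times gives at most $(l+1)!$ terms, each bounded by $L^K(L^K/b_j)^l\,l!^2$. With $l$ a small multiple of $(b_j/L^K)^{1/3}$, the coefficient is at most $L^K\exp(-c(b_j/L^K)^{1/3})$.

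The same holds for $\tilde u$, so $\mathcal H_\rho-\mathcal H_{\tilde\rho}$ has negligible Hilbert--Schmidt norm. Each of the two operators has Hilbert--Schmidt norm at most $n^K$. It remains to note that $|\det(1-T)-\det(1-\tilde T)|\leq\|T-\tilde T\|_1$ when $0\leq T,\tilde T\leq1$.
\end{proof}

Next, we move a general system to the circle. Let $N=n+\|\sigma_+\|_{C^1}+\|\sigma_-\|_{C^1}$ and $M\geq K_0\log N$, with $K_0$ sufficiently large. Define $H_M$ as $H$, with $g$ replaced by its periodization and $w$ by
$$w_M(y)=-\frac1M\sum_{0\neq\omega\in2\pi\mathbb Z/M}\widehat{w''}(\omega)\,\frac{e^{\ii\omega y}}{\omega^2}.$$
By Poisson summation, $w_M(y)=w(y)-(\pi-\zeta)y^2/M+\text{const}+O(e^{-cM})$ for $|y|\leq M/2$. Let $\ell$ be a periodic function obtained by cutting off $y$ outside $[-M/3,M/3]$. Since $q$ has mass zero and the backgrounds have exponentially small tails,
\begin{equation}\label{per}H=H_M+\frac{\pi-\zeta}M\langle\ell,q\rangle^2+O(e^{-cM})\end{equation}
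whenever all particles lie in $[-M/4,M/4]$.

Let $x_l$ run through the real and imaginary parts of $\hat q(\omega)/\sqrt j$ and $\hat d(\omega)/\sqrt j$, where $\omega=2\pi j/M$ and $j=j(l)\geq1$. Then,
$$-H_M=g_0[q_+]+g_0[q_-]-\frac{a_2(0)Q^2}{2M}+\frac12\sum_l\theta_lx_l^2,$$
where $1-\theta_l$ equals $a_1(\omega)/\pi\omega$ and $\omega a_2(\omega)/\pi$, respectively. In particular, $1-\theta_l\geq c\min(1,\omega)$ and $|\theta_l|\leq K(1+1/\omega)e^{-c\omega}$. With $\xi_l$ independent standard Gaussians,
\begin{equation}\label{hs}
\int^\ast e^{-H_M+\sum t_lx_l}=e^{-a_2(0)Q^2/2M}\,\E\int^\ast e^{g_0[q_+]+g_0[q_-]+\sum(t_l+\sqrt{\theta_l}\,\xi_l)x_l},
\end{equation}
with integration over the circle. The last integral has the form $I(\rho_+^\circ,f_+)I(\rho_-^\circ,f_-)$, where $\rho_\pm^\circ$ is the periodization of $\rho_\pm$ plus the constant $\pm Q/2M$. By Lemma \ref{cl}, its modulus is at most
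\begin{equation}\label{maj}\exp\Big(\frac12\sum_l\big(\re t_l+(\theta_l^+)^{1/2}\xi_l\big)^2\Big),\qquad\theta_l^+=\max(\theta_l,0).\end{equation}
Since $\prod_l(1-\theta_l^+)^{-1}\leq e^{KM}$, it follows that
\begin{equation}\label{pb}\left|\int^\ast e^{-H_M+\sum t_lx_l}\right|\leq\exp\Big(KM+KM\sum_l(\re t_l)^2-\frac{cQ^2}M\Big).\end{equation}

\begin{lemma}\label{al}
Let $s_1$ be real and $M\geq K_0\log N$. The configurations with a particle outside $[-M/8,M/8]$ contribute at most $e^{-cM}Z$ to $Z$. Moreover,
\begin{equation}\label{ub}Z\leq\exp\big(KM+M^Ks_1^2-cQ^2/M\big).\end{equation}
\end{lemma}

\begin{proof}
Order the particles as $y_1>\dots>y_k$, and let $e_j=e^{\delta y_j}$ with $\delta>0$ small. The integrand $D$ of $Z$ satisfies $\int^\ast\sum_j\partial_j(e_jD)=0$. The backgrounds and $s_1$ contribute
$$-(\pi-\zeta)k+s_1+O\big(N^K\min(1,e^{-cy_j})\big)$$
to $\partial_j\log D$. For $y>0$, we have $w'(y)\leq\pi-\zeta$ and $(e^{\delta y}-1)g'(y)\leq K\delta$. Hence, a pair $j<l$ contributes at most $(\pi-\zeta)(e_j-e_l)+K\delta e_l$ to $\sum_je_j\partial_j\log D$. Altogether,
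$$\int^\ast D\sum_je_j\big((\pi-\zeta)(2j-1)-|s_1|-K\delta j\big)\leq N^KZ.$$
For small $\delta$, this and its mirror image show that $\sum_je^{\delta|y_j|}$ has mean at most $N^K$, which gives the first statement. Then \eqref{ub} follows from \eqref{per} and \eqref{pb}, with $\sum t_lx_l=s_1\langle\ell,q\rangle$.
\end{proof}

\begin{proposition}\label{scp}
Fix $\ve>0$. Consider two systems with the same $n$ and the same charge $Q$, $|Q|\leq L^K$. If all the functions $\sigma_\pm$ are tame and supported in $J_\ve$, then the difference of the two partition functions is negligible.
\end{proposition}

\begin{proof}
Fix $r\geq2$ and let $M=L^r$. Let $0\leq\beta\leq1$ be a periodic cutoff, equal to $0$ for $|y|\leq M/8$ and to $1$ for $M/4\leq|y|\leq M/2$. For either system, consider the integral over the circle
$$Z_M=\int^\ast\exp\Big(-H_M-\frac{\pi-\zeta}M\langle\ell,q\rangle^2+\langle s_1\ell-M^{K_1}\beta,q\rangle\Big).$$
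If $K_1$ is large, \eqref{pb} shows that configurations not contained in $[-M/4,M/4]$ contribute $O(e^{-M})$. On the others we use \eqref{per} and Lemma \ref{al}. This gives $Z-Z_M=O(\exp(L^K-cM))$, with $K$ independent of $r$.

We linearize $\langle\ell,q\rangle^2$ by one more Gaussian variable $\xi_0$, which enters with an imaginary coefficient, and apply \eqref{hs}. The random functions $f_\pm$ are the same for both systems. Weighted by \eqref{maj}, the Gaussian measure has mass at most $\exp(M^K)$, and the $\xi_l$ are Gaussian with means and variances at most $M^K$. For large $K_2$, we may therefore restrict to $|\xi_0|\leq M^{K_2}$ and $|\xi_l|\leq M^{K_2}j(l)$, with an error $O(e^{-M})$. On this set $f_\pm$ are tame, by the exponential decay of $\theta_l$. By Lemma \ref{cl}, the two values of $Z_M$ differ by $O(e^{-M})$. Since $r$ is arbitrary, the proof is complete.
\end{proof}

\section{Asymptotics of the gas}\label{as}

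It is convenient to make the charge continuous. Fix an even bump function $\chi$ of integral $1$. For real $n$ and $Q$, let $Y_n(Q)$ be the partition function of the system
$$k_+=k_-=m=[n/2],\qquad\sigma_\pm=(m-n/2\mp Q/2)\chi,$$
which has charge $Q$. Let
$$z_n(s)=\int_{-\infty}^\infty e^{s_2Q}Y_n(Q)\,dQ.$$
We keep $\re s_2$ bounded. By \eqref{ub}, $|z_n(s)|\leq\exp(L^K)$. Moreover, given $r$, the range $|Q|\geq L^{K}$ contributes $O(\exp(-L^r))$ if $K$ is large, also after multiplication by a power of $n+|Q|$. We discard such ranges without further comment.

Put $X=(X_1,X_2)$, where $X_1(y)=q((y,\infty))$ and $X_2=d$. Viewing $s$ as a pair of constant functions, the integrand of $z_n(s)$ is $e^{-H+\langle s,X\rangle}$. For real $s$, we let $\E_s$ denote the corresponding normalized mean over $Q$ and the particles.

\begin{lemma}\label{lb}
For real $s$, $z_n(s)\geq e^{-KL^2}$. If $F$ is smooth and $|F|+|F'|\leq1$, then $\E_s|\langle F,q_\pm\rangle|^2\leq L^K$.
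\end{lemma}

\begin{proof}
Let $\vartheta_1,\dots,\vartheta_m\in(0,\pi)$ be the eigenangles of a random matrix in $SO(2m)$, with density $2^{(m-1)^2}\pi^{-m}m!^{-1}\prod_{j<k}(\cos\vartheta_j-\cos\vartheta_k)^2$. Substitute $\cos\vartheta=-\tanh(\pi y/2)$, so that $d\vartheta=\pi\mu\,dy$. Using $\int_0^\pi\log|2\cos\vartheta-2\cos\vartheta'|\,d\vartheta'=0$, the density becomes
$$\frac2{m!}\exp\big(g_1[\eta-m\mu]-\langle\log\mu,\eta-m\mu\rangle\big),\qquad g_1(y)=\log|\sinh(\pi y/2)|.$$
Let $E(y)=(\eta-m\mu)((y,\infty))$. The correlation kernel of the angles is a sum of two Dirichlet kernels, which gives the standard bound $\E\,E(y)^2\leq K\min(L,n^2e^{-\pi|y|/2})$.

We take two independent copies as a trial distribution for $Y_n(Q)$, $|Q|\leq1$. The functions $w''$ and $(g-g_1)''$ are integrable and $\log\mu$ is Lipschitz. Hence, the logarithm of the ratio between the integrand and the trial density has modulus at most $K+K\sum_\pm\int(E_\pm^2+|E_\pm|)$. Jensen's inequality gives $Y_n(Q)\geq e^{-KL^2}$.

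For the second statement, let $F$ be real and $M=L^2$. By Lemma \ref{al}, we may confine the particles to $[-M/8,M/8]$. We may then modify $F$ outside $[-M/3,M/3]$ to be periodic with mean zero. By \eqref{per}, \eqref{pb} and the first statement, $e^{|\langle F,q_\pm\rangle|}$ has mean at most $\exp(L^K)$ on the confined event. The moment bound follows.
\end{proof}

Let $\mathsf a$ be the Fourier multiplier acting on pairs of functions by $(a_1,a_2)$. Let $h=(h_1,h_2)$ be real, tame and supported in $J_\ve$. Adding $(-h_1'\pm h_2)/2$ to $\rho_\pm$ replaces $X$ by $X-h$ and $H$ by $H-\langle\mathsf ah,X\rangle+\frac12\langle h,\mathsf ah\rangle$. By Proposition \ref{scp}, the new partition function is $Y_n(Q-\int h_2)$ up to a negligible error. Integrating over $Q$ gives
\begin{equation}\label{ga}
\int dQ\int^\ast e^{-H+\langle s,X\rangle+t\langle\mathsf ah,X\rangle}=e^{t\langle s,h\rangle+t^2\langle h,\mathsf ah\rangle/2}\,z_n(s)+\text{negligible}
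\end{equation}
for bounded real $t$. Both sides are entire in $t$, and are bounded by $\exp(L^K)$ on compact sets, as is seen by taking real parts. By the two constants theorem, \eqref{ga} holds also for bounded complex $t$.

We will write
$$b(s)=\frac{s_1^2+2s_2^2}{\pi^2(1-\nu)},\qquad\mathcal E(s)=-\frac1{12}+\frac{2\nu^2}{3(1-\nu)}+b(s).$$

\begin{lemma}\label{rl}
For real $s$, $n^{-\mathcal E(s)}z_n(s)$ converges to a positive limit, with error $O(n^{-c})$ locally uniformly in $s$.
\end{lemma}

\begin{proof}
By Proposition \ref{scp} and Lemma \ref{lb}, the jumps of $\log z_n$ at even integers $n$ are negligible. It thus suffices to show that $n\partial_n\log z_n=\mathcal E(s)+O(n^{-c})$ between them.

Let $\psi(y)=\mu(y)^{-1}\int_{-\infty}^y(\chi-\mu)$, which tends to $\pm2/\pi$ exponentially fast at $\pm\infty$. We have
$$n\partial_n\rho_\pm=-(\psi\rho_\pm)'+(m-n/2\mp Q/2)(\psi\chi)'.$$
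The derivative of $Y_n(Q)$ in the direction of the second term is negligible, by Proposition \ref{scp}, the two constants theorem and Cauchy's estimate. The first term moves the backgrounds along the vector field $\psi$. We change variables so that the particles move in the same way. Put $\mathcal K_f(y,y')=\frac12(\psi(y)-\psi(y'))f'(y-y')$. The Jacobian supplies exactly the diagonal values of $\mathcal K_g$. Hence, up to a negligible error,
\begin{equation}\label{st}n\partial_n\log z_n=\E_s\big(\langle X_1,T_1X_1\rangle+\langle X_2,T_2X_2\rangle+s_1\langle\psi',X_1\rangle\big),\end{equation}
with the integral kernels $T_1=\partial_y\partial_{y'}\mathcal K_{w+g}$ and $T_2=\mathcal K_g$. Their derivatives of order $j$ are bounded by $K^{j+1}j!^2e^{-c|y|-c|y'|}$.

To compute the mean, let $f=(f_1,f_2)$ be real with $|f^{(j)}|\leq L^{K(j+1)}j!^2e^{-\delta|y|}$. The symbols $a_i^{\pm1}$ are analytic and of polynomial growth in a strip, so for small $\delta$ the function $\mathsf a^{-1}f$ satisfies bounds of the same kind. Let $h$ be its cutoff to $J_{1/2}$. Then, $f-\mathsf ah$ and its derivative are $O(n^{-c}e^{-c|y|})$, so $\E_s\langle f-\mathsf ah,X\rangle^2=O(n^{-c})$ by Lemma \ref{lb}. Applying Cauchy's formula to \eqref{ga}, we conclude that $\langle f,X\rangle$ has mean $\sum_is_i\hat f_i(0)/a_i(0)$ and variance $\langle f,\mathsf a^{-1}f\rangle$, up to $O(n^{-c})$.

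Now expand $T_i(y,y')\cosh(\delta y)\cosh(\delta y')$ as a Fourier integral. Its transform is $O(\exp(-c|\omega|^{1/2}))$, so frequencies exceeding $L^4$ can be discarded. To the others we apply the previous paragraph, by polarization. Thus, up to $O(n^{-c})$, we may compute \eqref{st} as if $X_i$ were stationary, with mean $s_i/a_i(0)$ and spectral density $1/a_i$.

The result depends only on $\tau_i(x)=\int T_i(y+x,y)\,dy$. Since $\int\psi'=4/\pi$, we have $\tau_1=-\frac2\pi(x(w+g)')''$ and $\tau_2=\frac2\pi xg'$, that is,
$$\hat\tau_1=\frac2\pi(\omega a_1'-a_1),\qquad\hat\tau_2=\frac2\pi(\omega a_2'+a_2).$$
The right-hand side of \eqref{st} is therefore, up to $O(n^{-c})$,
$$\frac{4s_1^2}{\pi a_1(0)}+\sum_{i=1}^2\left(\frac{\hat\tau_i(0)s_i^2}{a_i(0)^2}+\int\frac{\hat\tau_i}{a_i}\frac{d\omega}{2\pi}\right)=b(s)-\frac2{\pi^2}\int_0^\infty\log\frac{a_1a_2}{\pi^2}\,d\omega,$$
where we integrated by parts. Finally,
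$$\frac{a_1a_2}{\pi^2}=\frac{(1-e^{-(p-1)\omega})^2(1+e^{-2\omega})}{(1-e^{-p\omega})^2},$$
so the last integral equals $\pi^2/24-\pi^2\nu^2/(3(1-\nu))$. This gives $\mathcal E(s)$.
\end{proof}

We turn to complex $s$. In \eqref{ga}, take $t=-\ii$ and $h_i=\varphi\im s_i/a_i(0)$, where $\varphi$ is a cutoff equal to $1$ on $J_\ve$ except within distance $1$ of its endpoints. The left-hand side has modulus at most $z_n(\re s)$. The exponential on the right has modulus $\exp\sum_i(\im s_i)^2(|J_\ve|+O(1))/(2a_i(0))$. Hence, for large $n$,
\begin{equation}\label{cb}|z_n(s)|\leq2z_n(\re s)\,n^{-(1-2\ve)b(\im s)},\qquad|\im s_2|\leq L^2.\end{equation}
In particular, $n^{-\mathcal E(s)}z_n(s)=O(n^\ve)$ on compact sets, for every $\ve>0$. Consider the difference of its values at $n$ and $n'\in[n,2n]$. It is $O(n^{-c})$ for real $s$ and thus, by the two constants theorem in each variable, on every compact set. Summing dyadically, $n^{-\mathcal E(s)}z_n(s)$ converges at a power rate to an analytic function, which we call $2B(s)$.

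It remains to return to integer charges. By \eqref{sq}, Proposition \ref{scp} and Poisson summation, $C^{n^2}G_n(s)$ differs negligibly from
$$\sum_{Q\in n+2\mathbb Z}e^{s_2Q}Y_n(Q)=\frac12\sum_{j\in\mathbb Z}(-1)^{jn}z_n(s_1,s_2+\ii\pi j).$$
For fixed particles, the integrand of $z_n$ is Gaussian in $Q$ with a fixed variance, so $|z_n(s)|\leq z_n(\re s)e^{-c(\im s_2)^2}$. This justifies the summation and shows that the terms with $|j|>L$ contribute $O(e^{-cL^2})$. If $|\im s_2|<\pi/2$, then \eqref{cb} shows that the terms with $0<|j|\leq L$ contribute $O(n^{\re\mathcal E(s)-c})$. We have proved the following result.

\begin{proposition}\label{gp}
In the domain $|\re s_1|<(\pi-\zeta)/2$, $|\im s_2|<\pi/2$, there is an analytic function $B$, positive for real $s$, such that on each compact subset
$$G_n(s)=C^{-n^2}n^{\mathcal E(s)}\big(B(s)+O(n^{-c})\big)$$
for some $c>0$.
\end{proposition}

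We also need that $B$ is non-zero at one non-real point.

\begin{lemma}\label{nz}
We have $B(0,\ii\zeta/2)\neq0$.
\end{lemma}

\begin{proof}
The Hermitian matrix with entries $\sh(\ii)/\sh(y_j-y_k+\ii)$ has principal minors $\prod_{j<k,\;j,k\in S}e^{2g(y_j-y_k)}$, so it is positive definite for distinct $y_j$. Its mixed determinant is palindromic and, by \cite{bb}, has only negative zeros. With $n=2m+r$, the sum over $\epsilon$ in $G_n(0,\ii t)$ is therefore a positive multiple of $(\cos t)^r\prod_{j=1}^m(\cos2t+b_j)$, where $b_j\geq1$ depend on $y$. Hence, $G_n(0,\ii t)$ is non-negative and decreasing for $0\leq t\leq\pi/2$.

If $B(0,\ii\zeta/2)=0$, then $C^{n^2}G_n(0,\ii t)=O(n^{\mathcal E(0,\ii\zeta/2)-c})$ for $\zeta/2\leq t\leq\pi/2$. By continuity of $\mathcal E$, $B(0,\ii t)$ then vanishes on an interval, which contradicts $B(0,0)>0$.
\end{proof}

\section{Proof of the KLNS conjecture}\label{ps}

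Consider, in the strip $|\re\alpha|\leq\zeta$, the even function
$$F_n(\alpha)=C^{n^2}n^{\gamma-\alpha^2/(2\pi^2(1-\nu))}P_n(\alpha).$$
Since $\mathcal E(\zeta+\alpha,\ii\zeta+\ii\alpha/2)=-\gamma+\alpha^2/(2\pi^2(1-\nu))$, Lemma \ref{sl} gives the boundary values
$$F_n(-\zeta+\ii\tau)=C^{n^2}n^{-\mathcal E(s)}G_n(s),\qquad s=\Big(\ii\tau,\frac{\ii\zeta-\tau}2\Big),\quad\tau\in\R.$$
For every $0<\zeta<\pi$, these points lie in the domain of Proposition \ref{gp}. Moreover, \eqref{sq} and \eqref{ub}, with $s_1=0$ and $M=K_0L$, give
$$C^{n^2}|G_n(s)|\leq C^{n^2}G_n(0,-\tau/2)\leq n^{K(1+\tau^2)}.$$

Let $n\leq n'\leq2n$ and $f=F_n-F_{n'}$. On the boundary of the strip we thus have three estimates. For $|\tau|\leq2$, $f=O(n^{-c})$. For $|\tau|\leq T$, $f$ is bounded by a constant $K_T\geq1$. Everywhere, $|f|\leq n^{K(1+\tau^2)}$. For fixed $n$, $\log|f|$ is bounded above by a multiple of $1+|\alpha|^2$ in the strip, so it is majorized by the Poisson integral of its boundary values. Seen from the rectangle $|\re\alpha|\leq\zeta$, $|\im\alpha|\leq1$, the set $|\tau|\leq2$ has harmonic measure bounded from below, and the Poisson kernel decays exponentially in $\tau$. On this rectangle,
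$$\log|f|\leq\big(-c+Ke^{-cT}\big)\log n+\log K_T+K.$$
Fixing $T$ large, we get $f=O(n^{-\delta})$ for some $\delta>0$. Summing dyadically,
$$F_n(\alpha)=A(\alpha)+O(n^{-\delta})$$
uniformly on the closed rectangle, where $A$ is continuous, and analytic in the interior. By Lemma \ref{nz}, $A(-\zeta)=B(0,\ii\zeta/2)\neq0$, so $A$ does not vanish identically.

Finally, Theorem \ref{dt} gives
$$0<F_n(\ii\tau)\leq n^{\tau^2/(2\pi^2(1-\nu))}F_n(0),\qquad\tau\in\R.$$
In particular, $A(0)\geq0$. If $A(0)=0$, then $F_n(0)=O(n^{-\delta})$, and $A(\ii\tau)=0$ for all small $\tau$. This is impossible, so $A(0)>0$. We have reached our main result.

\begin{theorem}\label{mt}
Let $-1<\Delta<1$, and let $C$ and $\gamma$ be as in \eqref{cg}. Then, there exist $A>0$ and $\delta>0$, depending on $\Delta$, such that
$$P_n=A\,n^{-\gamma}C^{-n^2}\big(1+O(n^{-\delta})\big),\qquad n\to\infty.$$
\end{theorem}

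\begin{thebibliography}{99}

\bibitem{b2} N.\ Belousov, S.\ Derkachov, S.\ Kharchev and S.\ Khoroshkin, \emph{Baxter operators in Ruijsenaars hyperbolic system II. Bispectral wave functions}, Ann.\ Henri Poincar\'e 25 (2024).

\bibitem{b3} N.\ Belousov, S.\ Derkachov, S.\ Kharchev and S.\ Khoroshkin, \emph{Baxter operators in Ruijsenaars hyperbolic system III. Orthogonality and completeness of wave functions}, Ann.\ Henri Poincar\'e 25 (2024).

\bibitem{bb} J.\ Borcea and P.\ Br\"and\'en, \emph{Applications of stable polynomials to mixed determinants: Johnson's conjectures, unimodality, and symmetrized Fischer products}, Duke Math.\ J.\ 143 (2008), 205--223.

\bibitem{bo} A.\ Borodin and A.\ Okounkov, \emph{A Fredholm determinant formula for Toeplitz determinants}, Integral Equations Operator Theory 37 (2000), 386--396.

\bibitem{cp} F.\ Colomo and A.\ G.\ Pronko, \emph{On the partition function of the six-vertex model with domain wall boundary conditions}, J.\ Phys.\ A 37 (2004), 1987--2002.

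\bibitem{cns} N.\ Crawford, S.\ Ng and S.\ Starr, \emph{Emptiness formation probability}, Comm.\ Math.\ Phys.\ 345 (2016), 881--922.

\bibitem{gc} J.\ S.\ Geronimo and K.\ M.\ Case, \emph{Scattering theory and polynomials orthogonal on the unit circle}, J.\ Math.\ Phys.\ 20 (1979), 299--310.

\bibitem{hr} M.\ Halln\"as and S.\ Ruijsenaars, \emph{Joint eigenfunctions for the relativistic Calogero--Moser Hamiltonians of hyperbolic type. I. First steps}, Int.\ Math.\ Res.\ Not.\ (2014), 4400--4456.

\bibitem{jm} M.\ Jimbo and T.\ Miwa, \emph{Quantum KZ equation with $|q|=1$ and correlation functions of the XXZ model in the gapless regime}, J.\ Phys.\ A 29 (1996), 2923--2958.

\bibitem{j} K.\ Johansson, \emph{On fluctuations of eigenvalues of random Hermitian matrices}, Duke Math.\ J.\ 91 (1998), 151--204.

\bibitem{k1} N.\ Kitanine, J.\ M.\ Maillet, N.\ A.\ Slavnov and V.\ Terras, \emph{Spin-spin correlation functions of the XXZ-$1/2$ Heisenberg chain in a magnetic field}, Nuclear Phys.\ B 641 (2002), 487--518.

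\bibitem{k2} N.\ Kitanine, J.\ M.\ Maillet, N.\ A.\ Slavnov and V.\ Terras, \emph{Emptiness formation probability of the XXZ spin-$1/2$ Heisenberg chain at $\Delta=1/2$}, J.\ Phys.\ A 35 (2002), L385--L388.

\bibitem{k3} N.\ Kitanine, J.\ M.\ Maillet, N.\ A.\ Slavnov and V.\ Terras, \emph{Large distance asymptotic behaviour of the emptiness formation probability of the XXZ spin-$1/2$ Heisenberg chain}, J.\ Phys.\ A 35 (2002), L753--L758.

\bibitem{kmt} N.\ Kitanine, J.\ M.\ Maillet and V.\ Terras, \emph{Correlation functions of the XXZ Heisenberg spin-$1/2$ chain in a magnetic field}, Nuclear Phys.\ B 567 (2000), 554--582.

\bibitem{klns} V.\ E.\ Korepin, S.\ Lukyanov, Y.\ Nishiyama and M.\ Shiroishi, \emph{Asymptotic behavior of the emptiness formation probability in the critical phase of XXZ spin chain}, Phys.\ Lett.\ A 312 (2003), 21--26.

\bibitem{rv} E.\ M.\ Rains and M.\ Vazirani, \emph{Vanishing integrals of Macdonald and Koornwinder polynomials}, Transform.\ Groups 12 (2007), 725--759.

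\bibitem{rs} A.\ V.\ Razumov and Yu.\ G.\ Stroganov, \emph{Spin chains and combinatorics}, J.\ Phys.\ A 34 (2001), 3185--3190.

\bibitem{r} H.\ Rosengren, \emph{New proofs of determinant evaluations related to plane partitions}, Electron.\ J.\ Combin.\ 19 (2012).

\bibitem{s} M.\ Shcherbina, \emph{Fluctuations of linear eigenvalue statistics of $\beta$ matrix models in the multi-cut regime}, J.\ Stat.\ Phys.\ 151 (2013), 1004--1034.

\bibitem{stn} M.\ Shiroishi, M.\ Takahashi and Y.\ Nishiyama, \emph{Emptiness formation probability for the one-dimensional isotropic XY model}, J.\ Phys.\ Soc.\ Japan 70 (2001), 3535--3543.

\end{thebibliography}

\end{document}
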